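\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,bm}
\usepackage[centering]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\hdim}{\dim_H}
\DeclareMathOperator{\dist}{dist}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ch}{\mathcal H}
\newcommand{\cd}{\mathcal D}
\newcommand{\ce}{\mathcal E}
\newcommand{\cn}{\mathcal N}
\newcommand{\cp}{\mathcal P}
\newcommand{\cs}{\mathcal S}
\newcommand{\ba}{\mathbf a}
\newcommand{\bi}{\mathbf i}
\newcommand{\bp}{\mathbf p}
\newcommand{\bx}{\mathbf x}
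\newcommand{\bzero}{\mathbf 0}
\newcommand{\bxi}{{\bm\xi}}
\newcommand{\bta}{{\bm\theta}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Jarn\'ik-type theorem at every exponent]{Jarn\'ik-type theorem at every exponent\\ for planar Cantor dusts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ consist of the numbers in $[0,1]$ whose base $b$ digits belong to $\{0,\dots,m-1\}$, where $b^{1-\ve_0/2}\le m\le\ve_0b$ for a small absolute constant $\ve_0$, and let $\delta=\hdim(K\times K)$. We prove that for \emph{every} $\tau>1/2$ the $\tau$-well approximable points of $K\times K$ form a set of Hausdorff dimension
\[\max\Big\{\delta+\frac{3}{1+\tau}-2,\ \frac{\delta}{1+\tau}\Big\},\]
and that the points of exponent exactly $\tau$ have infinite Hausdorff measure in this dimension. This is the planar form of the Bugeaud--Durand conjecture for these sets, including the phase transition. It rests on an essentially optimal bound, valid at all scales, for the number of rational points near $K\times K$. The same results hold in higher dimensions.

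On the line, we obtain the conjectured formula on a proportion $1-\ve$ of the range of exponents preceding the predicted transition, for suitable sets of the same family.
\end{abstract}
\maketitle

\section{Introduction}
Fix $d\ge1$. We equip $\R^d$ with the maximum norm $|\cdot|$ and put $\|\bx\|=\dist(\bx,\Z^d)$. For $\tau>0$ and $\bta\in\R^d$, set
\[W_d(\tau,\bta):=\{\bx\in\R^d:\|q\bx-\bta\|<q^{-\tau}\text{ for infinitely many }q\in\N\}\]
and $W_d(\tau):=W_d(\tau,\bzero)$. The exponent of a point and its level sets are
\[\tau(\bx):=\sup\{\tau:\bx\in W_d(\tau)\},\qquad E_d(\tau):=\{\bx\in\R^d:\tau(\bx)=\tau\}.\]
In the ambient space, the sizes of these sets are known for all $\tau$.

\medskip
\noindent\textbf{Besicovitch--Jarn\'ik's theorem} (\cite{Bes,Jar}). \emph{For $\tau>1/d$, both $W_d(\tau)$ and $E_d(\tau)$ have Hausdorff dimension $\frac{d+1}{1+\tau}$.}
\medskip

Mahler \cite{Mah} asked how well the points of the middle-third Cantor set can be approximated by rationals. For typical points of a strongly irreducible self-similar set, the answer is given by the Khintchine-type theorem of B\'enard, He and Zhang \cite{BHZ1,BHZ2}. The counterpart of the Besicovitch--Jarn\'ik theorem is expected to look different from the classical statement. The next conjecture was made for the middle-third Cantor set in \cite{BD}, and is stated for all missing digits sets in \cite{CVY}.

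\medskip
\noindent\textbf{Conjecture BD} (\cite{BD,CVY}). \emph{Let $K\subset\R$ be a missing digits set of dimension $\kappa$. For every $\tau>1$,
\[\hdim\big(K\cap W_1(\tau)\big)=\max\Big\{\kappa+\frac2{1+\tau}-1,\ \frac{\kappa}{1+\tau}\Big\}.\]}

The first term is what one gets if the rationals are placed independently of $K$. The second comes from the rationals lying in $K$, and takes over at $\tau=1/(1-\kappa)$. Levesley, Salp and Velani \cite{LSV} showed that it is a lower bound (see \cite{AW} for higher dimensions), while Pollington and Velani \cite{PV} obtained the upper bound $2\kappa/(1+\tau)$.

Exact results have been found close to the Dirichlet exponent. Yu \cite{Yu} proved the formula for $\tau$ near $1$ and thick missing digits sets, and Chow, Varj\'u and Yu \cite{CVY} enlarged this class. Chow and Yu \cite{CY} counted rational points near thick missing digits sets in $\R^d$. Chen \cite{Chen} proved the expected upper bound for $\tau$ near $1$ on self-similar subsets of $\R$. He and Liao \cite{HL1} derived dimension bounds from a local counting property, and later removed the thickness assumptions altogether.

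\medskip
\noindent\textbf{Theorem HL} (\cite{HL2}). \emph{Let $F\subset\R^d$ be a strongly irreducible self-similar set of dimension $\delta>0$ satisfying the open set condition. There is $\ve_F>0$ such that
\[\hdim\big(F\cap W_d(\tau)\big)=\delta+\frac{d+1}{1+\tau}-d\qquad\text{for }\frac1d<\tau<\frac1d+\ve_F.\]}

None of these theorems reaches the phase transition, or shows that the second term is ever the true dimension. Here we compute the dimension for all exponents, for a family of self-similar sets in each dimension $d\ge2$. For integers $2\le m<b$, let
\[K=K(b,m):=\Big\{\sum_{j\ge1}a_jb^{-j}:a_j\in\{0,\dots,m-1\}\Big\},\]
and write $\kappa=\hdim K=\log m/\log b$ and $\delta=\hdim K^d=d\kappa$.

\begin{theorem}\label{t:main}
There is an absolute constant $\ve_0>0$ with the following property. Let $d\ge2$ and suppose that
\begin{equation}\label{eq:hyp}
b^{1-\ve_0/d}\le m\le\ve_0b.
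\end{equation}
For $\tau>1/d$, put
\[s(\tau):=\max\Big\{\delta+\frac{d+1}{1+\tau}-d,\ \frac{\delta}{1+\tau}\Big\}.\]
Then, for every $\tau>1/d$,
\[\hdim\big(K^d\cap W_d(\tau)\big)=s(\tau)\qquad\text{and}\qquad\ch^{s(\tau)}\big(K^d\cap E_d(\tau)\big)=\infty.\]
Moreover, $\hdim(K^d\cap W_d(\tau,\bta))\le s(\tau)$ for every $\bta\in\R^d$.
\end{theorem}

\begin{remark}
The transition takes place at $\tau=1/(d-\delta)$. Since $\tau(\bx)$ is invariant under invertible rational affine maps, the homogeneous statements hold whenever the digits form an arithmetic progression of length $m$. They also hold for the uniform Cantor set made of $m$ equally spaced pieces of ratio $1/b$. The dimensions allowed by \eqref{eq:hyp} are dense in $(d-\ve_0,d)$. The constant $\ve_0$ is effective, but very small.
\end{remark}

In dimension one, the method covers almost all of the first branch.

\begin{theorem}\label{t:line}
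For every $0<\ve<1/2$ there is $\ve'>0$ such that the following holds whenever $b^{1-\ve'}\le m\le\ve'b$.
\begin{enumerate}
\item If $2<1+\tau\le\frac{1-\ve}{1-\kappa}$ and $s=\kappa+\frac2{1+\tau}-1$, then
\[\hdim\big(K\cap W_1(\tau)\big)=s\qquad\text{and}\qquad\ch^s\big(K\cap E_1(\tau)\big)=\infty.\]
\item If $1+\tau>\frac{1-\ve}{1-\kappa}$, then $\frac{\kappa}{1+\tau}\le\hdim(K\cap W_1(\tau))\le\frac{1+\ve}{1+\tau}$.
\end{enumerate}
\end{theorem}

\begin{remark}
When $b/m$ exceeds a large power of $\log b$, the upper bounds in Theorem \ref{t:line} can also be extracted from the Fourier estimates in \cite{Yu,CVY}. We do not settle Conjecture BD in full for any subset of the line, and the middle-third Cantor set is outside our family.
\end{remark}

The main work lies in a counting theorem. Given vectors $\bta_q\in\R^d$ $(q\in\N)$, let
\[\cn(Q,r):=\#\Big\{(\bp,q)\in\Z^d\times\N:q\le Q,\ \dist\Big(\frac{\bp+\bta_q}{q},K^d\Big)\le r\Big\}.\]

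\begin{theorem}\label{t:count}
Let $d\ge2$ and assume \eqref{eq:hyp}. For every $\ve>0$, $Q\ge1$ and $0<r\le1$,
\[\cn(Q,r)\ll_{b,d,\ve}Q^\ve\big(Q^{d+1}r^{d-\delta}+Q^\delta\big),\]
uniformly in the vectors $\bta_q$.
\end{theorem}

\begin{remark}
This is the $d$-dimensional form of the counting conjecture in \cite[\S2.2]{BD}. Both terms are needed: the first is the order of the average of $\cn(Q,r)$ over the shifts, and the second is contributed by a single power of $b$. For $d=1$ the statement is false, because every $q$ may contribute one point and $Q>Q^\kappa$. Our arguments are uniform in the shifts, and this is why they stop short of the transition on the line.
\end{remark}

\begin{remark}
We outline the proof of Theorem \ref{t:count}. A denominator $q$ of size $b^n$ admits $O(m^n)$ numerators $p$ with $p/q$ very close to $K$. Suppose that it admits $m^ne^{-cn}$ of them, and that this is more than the expected number. We would like there to be at most $e^{2cn}$ such $q$. For large $c$, this follows from Fourier expansion and the divisor bound, as in \cite{Yu,CVY}. For smaller $c$ that argument fails, and we first enlarge the set of numerators by taking a sum of dilates. This works down to an absolute constant $c_0$. Below $c_0$ we prove an inverse theorem: if $q$ is coprime to $b$, then almost all of $q$ divides some $b^k-1$. The cofactor is then handled by the previous step. It is essential that the constants in these steps do not depend on $b$ or $m$, since only then do they apply at the transition itself.
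\end{remark}

From now on, implied constants and the meaning of ``$n$ large'' may depend on $b$ and $d$. \emph{Absolute} constants depend on no parameter. We write $q\sim b^n$ for $b^{n-1}<q\le b^n$, and $X\lessapprox Y$ if $X\ll_\ve e^{\ve n}Y$ for every $\ve>0$. Put
\[\rho:=m/b=b^{\kappa-1}.\]
The pair $(b,m)$ is called \emph{$\ve$-admissible} if $b^{1-\ve}\le m\le\ve b$. For small $\ve$, this forces $b$, $m$ and $1/\rho$ to be large, and $m$ to exceed a large power of $1/\rho$.

\subsection*{Organization of the paper}
Section \ref{s:prelim} contains a criterion for infinite Hausdorff measure and the basic counting estimates. Theorem \ref{t:count} is proved in Sections \ref{s:tail} and \ref{s:extremal}. The upper and lower bounds in Theorems \ref{t:main} and \ref{t:line} occupy Sections \ref{s:upper} and \ref{s:lower}.

\section{Hausdorff measure and basic counting estimates}\label{s:prelim}
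Identify $\T=\R/\Z$ with $[0,1)$. For an integer $L\ge0$, let
\[K_L=K_L(m):=\{x\in\T:\{b^jx\}<m/b\text{ for }0\le j<L\}.\]
This is a union of $m^L$ half-open $b$-adic intervals of length $b^{-L}$, and it contains $K$.

\subsection{A criterion for infinite Hausdorff measure}
A \emph{cylinder of level $k$} is one of the $b$-adic cubes $B$ of side $|B|=b^{-k}$ that make up $K_k^d$. We put $\mu(B)=m^{-dk}=|B|^\delta$. The next lemma is a version of the usual Cantor construction, and replaces the Hausdorff content criterion used in \cite{HL1,HL2}.

\begin{lemma}\label{l:cantor}
Let $0<s\le\delta$, $\tau>0$ and $C\ge1$. Suppose that for each cylinder $B$ and each $\ve>0$ there are an integer $L$, larger than the level of $B$, and a probability distribution $\nu$ on the level $L$ cylinders in $B$, such that:
\begin{enumerate}
\item every point $\bx$ of a level $L$ cylinder of positive mass satisfies $\|q\bx\|\le q^{-\tau+\ve}$ for some $q\ge1/\ve$;
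\item $\nu(B')\le\max\{C\mu(B')/\mu(B),\ \ve|B'|^s\}$ for all cylinders $B'\subset B$ of level at most $L$;
\item $\nu(B')\le\ve|B'|^s$ for all cylinders $B'$ of level $L$.
\end{enumerate}
Then $\ch^s(\{\bx\in K^d:\tau(\bx)\ge\tau\})=\infty$.
\end{lemma}

\begin{proof}
Give the unit cube mass $1$. At stage $i\ge1$, distribute the mass of each cylinder of the previous stage according to the hypothesis with $\ve=1/i$. In the limit we get a probability measure $\lambda$ on $K^d$, carried by $\{\tau(\bx)\ge\tau\}$. A cylinder $B$ of stage $i$ has $\lambda(B)\le|B|^s/i$ by (3). If $B'\subset B$ has level at most that of the stage $i+1$ cylinders in $B$, then (2) gives
\[\lambda(B')\le\max\Big\{\frac Ci|B|^s\Big(\frac{|B'|}{|B|}\Big)^\delta,\ \frac{|B'|^s}{i+1}\Big\}\le\frac Ci|B'|^s.\]
Every stage is finite, so $\lambda(B')=o(|B'|^s)$ uniformly as $|B'|\to0$. A set of diameter at most $b^{-k}$ meets $O(1)$ cylinders of level $k$, and the mass distribution principle finishes the proof.
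\end{proof}

\subsection{The counting function}
The quantity studied in this paper is
\[N_m(q,L):=\max_{t\in\T}\#\{p\in\Z/q\Z:t+p/q\in K_L(m)\}.\]
It is non-decreasing in $m$ and non-increasing in $L$. Since a half-open interval of length $b^{-n}$ contains at most one of the points $t+p/q$ when $q\le b^n$,
\begin{equation}\label{eq:trivial}
N_m(q,L)\le m^n\qquad\text{if $q\le b^n$ and $L\ge n$}.
\end{equation}
We also have
\begin{equation}\label{eq:monotone}
N_m(q,L)\le2\rho^{L-L'}N_m(q,L')\qquad\text{for }L\le L'.
\end{equation}
Indeed, if $x\in K_L$ and $y$ is uniformly distributed in $[-b^{-L},b^{-L}]$, then $x+y\in K_{L'}$ with probability at least $\rho^{L'-L}/2$.

For a smooth function $F$ on $\T$ and any $t\in\T$, orthogonality gives
\begin{equation}\label{eq:poisson}
\bigg|\frac1q\sum_{p\bmod q}F\Big(t+\frac pq\Big)-\widehat F(0)\bigg|\le\ce_F(q):=\sum_{\xi\ne0,\ q\mid\xi}|\widehat F(\xi)|.
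\end{equation}
Following Yu \cite{Yu}, we sum $\ce_F(q)$ over $q$ by means of the divisor bound. Expanding $\one_{K_L}$ directly would cost a factor of about $\log m$ per digit; see \cite{CVY}. A truncation in the manner of Brun's sieve reduces this to an absolute constant, while changing the main term only by a bounded factor.

\begin{lemma}\label{l:fourier}
There is an absolute constant $A\ge8$ such that the following holds. Let $2\le m\le b/8$ and $0\le k<L$, and let $I$ be one of the $m^k$ intervals of $K_k$. There are smooth functions with $0\le F^-\le\one_{I\cap K_L}\le F^+$ such that $|\widehat{F^\pm}|$ does not depend on $I$,
\[\tfrac14m^{-k}\rho^L\le\widehat{F^\pm}(0)\le4m^{-k}\rho^L,\qquad\text{and}\qquad\sum_{\xi\in\Z}|\widehat{F^\pm}(\xi)|(1+|\xi|)^{1/\log b}\ll A^L.\]
In particular, $\sum_{q\ge1}\ce_{F^\pm}(q)\ll A^L$.
\end{lemma}

\begin{proof}
Let $\cd=\{0,\dots,m-1\}$ and $\lambda_i=2^{-i}m$. For $i\ge0$ and $a\in\Z$, define
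\[g_i(a)=\min\Big\{1,\ \max\Big\{0,\ 2-\frac{\dist(a,\{-1,m\})}{\lambda_i}\Big\}\Big\},\qquad f_i=(g_i-g_{i+1})\one_\cd\ge0.\]
On $\cd$ we have $g_0=1$, and $g_i=0$ as soon as $\lambda_i\le1/2$. We therefore use only the indices with $\lambda_i>1/2$, and have
\[\sum_if_i=\one_\cd,\qquad\sum_{i'\ge i}f_{i'}\le g_i.\]

Let $u$ be $f_i$ or $g_i$, and write $\lambda=\lambda_i$ and $\widehat u(y)=\sum_au(a)e^{-2\pi\mathrm iay}$. Then $0\le u\le1$ and $|u(a+1)-u(a)|\le3/\lambda$. The support of $u$ has at most $12\lambda$ elements and lies in a block of $5m\le b-1$ consecutive integers. Put $w(y)=1+\lambda^2|1-e^{2\pi\mathrm iy}|^2$. For every $y$, Parseval's identity on $\Z/b\Z$ and a direct summation give, respectively,
\[\frac1b\sum_{j=0}^{b-1}(w|\widehat u|^2)\Big(y+\frac jb\Big)\le A_0\lambda\qquad\text{and}\qquad\frac1b\sum_{j=0}^{b-1}\frac1{w(y+j/b)}\le\frac{A_0}\lambda,\]
with $A_0\ge1$ absolute. By the Cauchy--Schwarz inequality,
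\begin{equation}\label{eq:onedigit}
\frac1b\sum_{j=0}^{b-1}\Big|\widehat u\Big(y+\frac jb\Big)\Big|\le A_0.
\end{equation}

Let $\ell=L-k$, write $|\bi|_1=i_1+\dots+i_\ell$, and define functions on $\Z^\ell$ by
\[G^-=\sum_{|\bi|_1<10\ell}f_{i_1}\otimes\dots\otimes f_{i_\ell},\qquad G^+=G^-+\sum_{|\bi|_1=10\ell}g_{i_1}\otimes\dots\otimes g_{i_\ell}.\]
Every $\bi$ with $|\bi|_1\ge10\ell$ dominates, coordinate by coordinate, a vector with sum $10\ell$. Hence $G^-\le\one_{\cd^\ell}\le G^+$. There are at most $\binom{11\ell}{\ell}\le30^\ell$ terms in all, so the total mass of $G^+-G^-$ is at most $(30\cdot12\cdot2^{-10}m)^\ell\le m^\ell/2$.

Fix smooth compactly supported functions $0\le\varphi^-\le\one_{[0,1)}\le\varphi^+$ on $\R$, with integrals $1/2$ and $2$. Let $x_I$ be the left endpoint of $I$, and set
\[F^\pm(x)=\sum_{z\in\Z}\sum_{\ba\in\Z^\ell}G^\pm(\ba)\,\varphi^\pm\bigg(b^L\Big(x+z-x_I-\sum_{j=1}^\ell a_jb^{-k-j}\Big)\bigg).\]
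All assertions except the bound for the Fourier series are now clear. A term $u_1\otimes\dots\otimes u_\ell$ of $G^\pm$ contributes to $\widehat{F^\pm}(\xi)$ a number of modulus
\[|\widehat{\varphi^\pm}(\xi/b^L)|\cdot b^{-L}\prod_{j=1}^\ell|\widehat{u_j}(\xi/b^{k+j})|.\]
The second factor has period $b^L$. Summing over the digits of $\xi$ from the highest down, and using \eqref{eq:onedigit} at each of the first $\ell$ steps, shows that its sum over a period is at most $A_0^\ell$. Since $\widehat{\varphi^\pm}$ decays rapidly and $(b^L)^{1/\log b}=e^L$, we may take $A=30eA_0$. Finally, $\xi\neq0$ has $O(|\xi|^{1/\log b})$ divisors.
\end{proof}

Taking $k=0$ and applying \eqref{eq:poisson} to $F^+$, we obtain the following.

\begin{corollary}\label{c:fourier}
If $2\le m\le b/8$ and $L\ge1$, then
\begin{gather}
\#\{q\in\N:N_m(q,L)>5q\rho^L\}\ll(A/\rho)^L,\label{eq:markov}\\
\sum_{q\le Q}N_m(q,L)\ll Q^2\rho^L+QA^L.\label{eq:firstmoment}
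\end{gather}
\end{corollary}

\section{Proof of Theorem \ref{t:count}: denominators that are far from extremal}\label{s:tail}
We first show that near-equality in \eqref{eq:trivial} passes to larger digit sets with almost no loss.

\begin{lemma}\label{l:dilate}
For every $0<\phi<1$ there is $\ve>0$ such that the following holds for $\ve$-admissible $(b,m)$. Let $L\ge n\ge2\phi^{-1}\log b$, $q\sim b^n$, $c\ge0$ and $\sqrt\rho\le\sigma\le1$. Then
\[N_m(q,L)\ge m^ne^{-cn}\quad\Longrightarrow\quad N_{\lfloor\sigma b\rfloor}(q,L)\ge q\sigma^ne^{-(c+\phi c+\phi)n}.\]
\end{lemma}

\begin{proof}
Let $k=\lceil4/\phi\rceil$ and $U=\sigma/\rho\in[\rho^{-1/2},\rho^{-1}]$. If $\ve$ is small, the prime number theorem provides distinct primes $u_1,\dots,u_k$ in $[e^{-\phi/4}U,U-1]$, and their product $P$ satisfies $P\le\rho^{-k}\le m$.

Let $X\subset K_L(m)$ be a set of $N_m(q,L)$ points in a coset of $\frac1q\Z$. Taking the first $n$ digits maps $X$ bijectively onto a set $Y\subset\{0,\dots,m-1\}^n$. By the Chinese remainder theorem,
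\[m^ne^{-cn}\le\#Y\le\Big(\frac{2m}P\Big)^n\prod_{i=1}^k\#(Y\bmod u_i).\]
Hence one of the primes, say $u$, satisfies $\#(Y\bmod u)\ge u^ne^{-(c+1)n/k}$. Translates of $uY$ by vectors that are incongruent modulo $u$ are disjoint, so
\[\#\{u\ba+\ba':\ba,\ba'\in Y\}\ge(um)^ne^{-cn-(c+1)n/k}.\]

For $x,x'\in X$ and $j<L$, we have $u\{b^jx\}+\{b^jx'\}<(u+1)m/b\le\lfloor\sigma b\rfloor/b$. So the points $ux+x'$ belong to $K_L(\lfloor\sigma b\rfloor)$, and they lie in one coset of $\frac1q\Z$. If $\ba,\ba'$ are the digit vectors of $x,x'$, then $0\le ua_j+a'_j<b$ and
\[0\le ux+x'-\sum_{j=1}^n(ua_j+a_j')b^{-j}<(u+1)b^{-n}.\]
Thus each value of $ux+x'$ arises from at most $u+1\le b$ vectors $u\ba+\ba'$. The lemma follows from $um\ge e^{-\phi/4}\sigma b$, $b^n\ge q$ and $b\le e^{\phi n/2}$.
\end{proof}

\begin{proposition}\label{p:tail}
For every $0<c_0<1$ there is $\ve_1>0$ such that the following holds for $\ve_1$-admissible $(b,m)$. If $L\ge n/\ve_1$ and $c\ge c_0$, then
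\[\#\big\{q\sim b^n:N_m(q,L)\ge m^ne^{-cn}\text{ and }N_m(q,L)>5q\rho^L\big\}\ll_{c_0}e^{3cn/2}.\]
\end{proposition}

\begin{proof}
We may assume that $n$ is large and that $\rho\le A^{-10}$. Put $\Lambda=\log(1/\rho)$, $c_1=100\log A$ and $\phi=c_0/100$, so that $c+\phi c+\phi\le1.02c$. Let $q$ belong to the set in question.

\smallskip
\noindent{\bf Case 1}: $c\ge5\Lambda$. Let $\ell=\min\{L,\lceil(1+c/\Lambda)n\rceil+1\}$. Then $N_m(q,\ell)>5q\rho^\ell$. This is assumed if $\ell=L$, and otherwise it follows from $N_m(q,\ell)\ge q\rho^ne^{-cn}\ge q\rho^{\ell-1}$. By \eqref{eq:markov}, the number of $q$ is
\[\ll(A/\rho)^\ell\le e^{1.1\Lambda\ell}\ll e^{1.1(\Lambda+c)n}\le e^{1.32cn}.\]

\noindent{\bf Case 2}: $c_1\le c<5\Lambda$. Apply Lemma \ref{l:dilate} with $\sigma=e^{-c/10}\ge\sqrt\rho$. For $m'=\lfloor\sigma b\rfloor$ it gives $N_{m'}(q,L)\ge qe^{-1.12cn}$. Let $\rho'=m'/b=e^{-\Lambda'}$, so that $\Lambda'\ge c/10\ge10\log A$. The integer $\ell=\lceil1.12cn/\Lambda'\rceil+1$ is at most $12n+2\le L$, and $N_{m'}(q,\ell)>5q(\rho')^\ell$. By \eqref{eq:markov} for $m'$, the number of $q$ is $\ll e^{1.1\Lambda'\ell}\ll e^{1.24cn}$.

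\smallskip
\noindent{\bf Case 3}: $c_0\le c<c_1$. Apply Lemma \ref{l:dilate} with $\sigma=e^{-\phi}$. For $m'=\lfloor\sigma b\rfloor$ it gives
\begin{equation}\label{eq:weakbias}
N_{m'}(q,L)\ge qe^{-1.03cn}.
\end{equation}
Fix a real trigonometric polynomial $g$ of mean zero with $g\ge1$ on $[0,\sigma]$, and fix $\Gamma\ge2$ with $\sum_\xi|\widehat g(\xi)|\le\Gamma$. These depend only on $c_0$, so we may assume that $b>\deg g$. Then every non-empty product of distinct functions $g(b^jx)$, $j\ge0$, has mean zero. Let $S(x)=\sum_{0\le j<\ell}g(b^jx)$. As in the proof of Azuma's inequality, the bound $e^{ty}\le\cosh(t\Gamma)+(y/\Gamma)\sinh(t\Gamma)$ for $|y|\le\Gamma$ gives $\int e^{tS}\le e^{\ell t^2\Gamma^2/2}$ for all real $t$. Now use $y^{2r}\le(2r/(et))^{2r}(e^{ty}+e^{-ty})$ with $t^2=2r/(\ell\Gamma^2)$. We find that $F=(S/\ell)^{2r}$ satisfies
\[\widehat F(0)\le2(r\Gamma^2/\ell)^r\qquad\text{for all }r,\ell\in\N.\]

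Define $\alpha\in(0,1)$ by $\Gamma^{2\alpha}=e^{c_0/10}$, and choose an integer $R$ with $(\Gamma^2/R)^\alpha\le e^{-2c_1}$. Take $r=\lceil\alpha n\rceil\le n$ and $\ell=Rn$. As $R$ depends only on $c_0$, we may assume that $\ell\le L$. Then $F\ge0$ everywhere, $F\ge1$ on $K_L(m')$, and $\widehat F(0)\le2e^{-2c_1n}$. By \eqref{eq:poisson} and \eqref{eq:weakbias},
\[\ce_F(q)\ge\tfrac12e^{-1.03cn}.\]
On the other hand, $\sum_\xi|\widehat F(\xi)|\le\Gamma^{2r}\ll e^{c_0n/10}$ and $\deg F=e^{O(n)}$. The divisor bound yields $\sum_q\ce_F(q)\ll e^{c_0n/5}$, so the number of $q$ is $\ll e^{1.23cn}$.
\end{proof}

\begin{corollary}\label{c:tail}
Under the hypotheses of Proposition \ref{p:tail}, for $d\ge2$,
\[\sum_{q\sim b^n}\min\{N_m(q,L),m^ne^{-cn}\}^d\ll_{c_0}b^n(b^n\rho^L)^d+m^{dn}e^{-(d-3/2)cn}.\]
\end{corollary}

\begin{proof}
The case $n=0$ is trivial. The first term accounts for all $q$ with $N_m(q,L)\le5q\rho^L$. For each $i\ge0$, Proposition \ref{p:tail} shows that the minimum lies in $(m^ne^{-cn-i-1},m^ne^{-cn-i}]$ for $O(e^{3(cn+i)/2})$ of the other $q$. It remains to sum a geometric series.
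\end{proof}

\section{Proof of Theorem \ref{t:count}: nearly extremal denominators}\label{s:extremal}
Throughout this section, $\eta=10^{-7}$.

\subsection{An inverse theorem}
\begin{proposition}\label{p:inverse}
There are absolute constants $c_2\in(0,\eta)$ and $b_0$ such that the following holds for $b\ge b_0$ and large $n$. If $q\sim b^n$ is coprime to $b$ and
\[N_{\lfloor b/2\rfloor}(q,2n)\ge q\,2^{-n}e^{-c_2n},\]
then $q/\gcd(q,b^k-1)\le b^{\eta n}$ for some $1\le k\le3n$.
\end{proposition}

We first fix the constants. Choose $r>2$ with $(2/\pi)^{r-2}\le\eta/4$, and put
\[c_2=\frac\eta{4r},\qquad\zeta=\frac\eta{40r}.\]
Let $\chi=\one_{[0,1/2]}$ on $\T$. Thus $\|\chi\|_2^2=\widehat\chi(0)=1/2$, $|\widehat\chi(\pm1)|=1/\pi$, and $|\widehat\chi(a)|\le1/(3\pi)$ for $|a|\ge2$. Fix a real trigonometric polynomial $f\ge\chi$ with $\|f-\chi\|_2\le\zeta$, and let $D$ be its degree. The base $b$ will be large in terms of $D$.

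Define a probability distribution on $\Z$ by $P(a)=|\widehat f(a)|^2/\|f\|_2^2$, and extend it by zero to $\Q$. Up to errors smaller than $10^{-3}$, the values of $\sqrt P$ are $0.707$ at $0$ and $0.450$ at $\pm1$, and they are at most $0.151$ elsewhere. In particular $P\le0.51$. For rational $\alpha\ne0$ and $\beta$, we have
\begin{equation}\label{eq:affinity}
\sum_{a\in\Q}\sqrt{P(a)P(\alpha a+\beta)}\le\begin{cases}1&\text{if $\alpha=\pm1$ and $\beta=0$},\\ \lambda:=31/32&\text{otherwise}.\end{cases}
\end{equation}
Indeed, the sum equals $1-\frac12\sum_a(\sqrt{P(a)}-\sqrt{P(\alpha a+\beta)})^2$. In the second case one of these squares is at least $1/16$: take $a=0$ if $\beta\ne0$, and $a=1$ if $\beta=0$.

Let $\cp_\ell$ be the set of integers $h=\sum_{0\le j<\ell}h_jb^j$ with integer digits $|h_j|\le D$. The digits are determined by $h$, and we put $h_j=0$ for all other $j\in\Z$. Write $P_\ell(h)=\prod_{0\le j<\ell}P(h_j)$. The next lemma says that, among rational multipliers of moderate height, only those of the form $\pm b^i$ come close to preserving $P_\ell$.

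\begin{lemma}\label{l:multiplier}
Let $s\ge1$ and $\ell>3s$ be integers. Let $\gamma=V/U$, where $U,V$ are integers with $0<|U|,|V|<b^s$. If $\gamma$ is not of the form $\pm b^i$ with $i\in\Z$, then
\[\Sigma:=\sum_{h\in\cs}\sqrt{P_\ell(h)P_\ell(\gamma h)}\le e^{-(\ell-3s)/140},\qquad\text{where }\cs=\{h\in\cp_\ell:\gamma h\in\cp_\ell\}.\]
\end{lemma}

\begin{proof}
If $\cs=\{0\}$, then $\Sigma=P(0)^\ell$ and we are done. Assume that $\cs\ne\{0\}$.

We begin with an observation on leading digits. Call a finite sum $\sum_{j\in\Z}z_jb^j$ \emph{short} if its digits are integers with $|z_j|\le4D$. A non-zero short sum equals its leading term times $1+O(D/b)$, with an absolute implied constant. Suppose that $z$ and $\vartheta z$ are non-zero short sums, with leading terms $ab^j$ and $a'b^{j+i}$. Then
\begin{equation}\label{eq:leading}
\vartheta=\alpha b^i\big(1+O(D/b)\big),\qquad\alpha=a'/a.
\end{equation}
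The numerator and denominator of $\alpha$ are at most $4D$ in modulus. So for large $b$ the pair $(\alpha,i)$ is determined by $\vartheta$; we call it the \emph{type} of $\vartheta$. Consequently, if $z$ and $\vartheta z$ are short and the digits of $z$ above position $j$ vanish, then the digit of $\vartheta z$ at position $j+i$ is $\alpha z_j$.

Let $(\alpha,i)$ be the type of $\gamma$. By \eqref{eq:leading}, $|i|\le s$. For $h\in\cs$ and $j\in\Z$, put
\[\beta_j(h)=(\gamma h)_{j+i}-\alpha h_j.\]
Applying the observation to differences of elements of $\cs$, we see that $\beta_j(h)$ depends only on the digits of $h$ above position $j$. Let $J$ be the set of $j$ such that both $j$ and $j+i$ lie in $[0,\ell)$. If $j\in[0,\ell)\setminus J$, then $h_j=-\beta_j(h)/\alpha$ is determined by the higher digits. Dropping some factors that are at most $1$, we get
\[\Sigma\le\sum_{h\in\cs}T(h),\qquad T(h):=\prod_{j\in J}\sqrt{P(h_j)P(\alpha h_j+\beta_j(h))}.\]
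Sums of this kind will be estimated one digit at a time, starting from the lowest, with the higher digits held fixed. If $\alpha\ne\pm1$, then \eqref{eq:affinity} gives $\Sigma\le\lambda^{\#J}\le\lambda^{\ell-s}$, which is enough.

Now let $\alpha=\pm1$. The number $\vartheta=\gamma b^{-i}-\alpha$ is non-zero by assumption, so $b^{-2s}\le|\vartheta|=O(D/b)$. For $h\in\cs$ we have $\vartheta h=\sum_j\beta_j(h)b^j$, with integer digits of modulus at most $2D$. Hence $\vartheta$ has a type $(\alpha',-i')$, and $1\le i'\le2s$. By the observation, $\beta_{j-i'}(h)-\alpha'h_j$ depends only on the digits of $h$ above position $j$. Therefore, when those digits are fixed, at most one value of $h_j$ gives $\beta_{j-i'}(h)=0$.

Let $J'=\{j\in J:j-i'\in J\}$, so that $\#J'\ge\ell-3s$. Let $Z(h)$ be the number of $j\in J'$ with $\beta_{j-i'}(h)\ne0$. We claim that
\[\sum_{h\in\cs}T(h)\lambda^{-Z(h)}\le1\qquad\text{and}\qquad\sum_{h\in\cs}T(h)\lambda^{Z(h)}\le e^{-\#J'/70}.\]
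For the first inequality, attach the weight coming from $j\in J'$ to the sum over the digit $h_{j-i'}$, and use \eqref{eq:affinity}. For the second, attach it to the sum over $h_j$. That sum is then at most $\lambda+0.51(1-\lambda)\le e^{-1/70}$. The lemma follows from the claim by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:inverse}]
For any set $J\subset\{0,\dots,2n-1\}$, the function $\prod_{j\in J}f(b^jx)$ majorizes the indicator of $K_{2n}(\lfloor b/2\rfloor)$. Averaging it over a coset of $\frac1q\Z$ gives
\begin{equation}\label{eq:relations}
2^{-n}e^{-c_2n}\le\sum_{\substack{(h_j)\in\Z^J\\ q\,\mid\,\sum_{j\in J}h_jb^j}}\ \prod_{j\in J}|\widehat f(h_j)|.
\end{equation}
Put $w=n-1$ and $s=\lfloor\eta n\rfloor$. Two elements of $\cp_\ell$ differ by less than $b^\ell$. As $q>b^w$, the elements of $\cp_w$ are distinct modulo $q$.

\smallskip
\noindent{\bf Step 1}: \emph{there are integers $U,V$ with $0<|U|,|V|<b^s$ and $q\mid U+b^wV$.}
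Take $J=[0,w+s)$. The sum in \eqref{eq:relations} then runs over the triples $(h,g,h')\in\cp_s\times\cp_{w-s}\times\cp_s$ with
\[q\mid h+b^sg+b^wh'.\]
Such a triple is determined by $h'$, because $h+b^sg\in\cp_w$. It is also determined by $h$, because $g+b^{w-s}h'\in\cp_w$ and $\gcd(q,b)=1$. If two distinct triples have the same $g$, their difference provides $U$ and $V$.

Suppose instead that $g$ also determines the triple. Define $p>2$ by $2/p+1/r=1$. By H\"older's inequality, the sum in \eqref{eq:relations} is at most $\|\widehat f\|_p^{2s}\|\widehat f\|_r^{w-s}$. Now $\|\widehat\chi\|_p^p\le2^{2-p}\|\widehat\chi\|_2^2$ and $\sum_{a\ne0}|\widehat\chi(a)|^2=1/4$, so
\[\|\widehat\chi\|_p^2\le2^{-1-1/r},\qquad\|\widehat\chi\|_r^r\le2^{-r}+\tfrac14\pi^{2-r}\le2^{-r}e^{\eta/4}.\]
Replacing $\chi$ by $f$ increases each of these norms by at most $\zeta$, hence by a factor of at most $e^{2\zeta}$. The sum in \eqref{eq:relations} is therefore at most
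\[2^{-w}\exp\Big(-\frac{s\log2}r+\frac{\eta n}{4r}+4\zeta n\Big)\ll2^{-n}e^{-\eta n/(3r)}.\]
This contradicts \eqref{eq:relations} for large $n$.

\smallskip
\noindent{\bf Step 2}: \emph{$V/U=\pm b^i$ for some $i\in\Z$.}
Let $\ell=w-s-1$ and take $J=[0,\ell)\cup[w,w+\ell)$. The sum in \eqref{eq:relations} runs over $h,h'\in\cp_\ell$ with $q\mid h+b^wh'$. For such a pair, $q$ divides $Vh-Uh'$, which has modulus less than $2b^{s+\ell}<q$. Hence $h'=(V/U)h$. If $V/U$ were not of the required form, Lemma \ref{l:multiplier} would give
\[2^{-n}e^{-c_2n}\le\|f\|_2^{2\ell}e^{-n/280}\ll2^{-n}e^{(\eta+4\zeta-1/280)n},\]
which is false for large $n$.

\smallskip
We conclude that $q\mid U(1\pm b^{w+i})$ with $|i|<s$. Thus $q\mid U(b^k-1)$ for $k=2(w+i)\le3n$, and $|U|<b^{\eta n}$.
\end{proof}

\subsection{Nearly extremal denominators coprime to the base}
Fix the absolute constant $c_0=c_2/4$, and let $\ve_1$ be given by Proposition \ref{p:tail}. For the rest of the section we assume that $d\ge2$ and that \eqref{eq:hyp} holds, with $\ve_0\le\ve_1/100$ a sufficiently small absolute constant. Then both $(b,m)$ and $(b,3m)$ are $\ve_1$-admissible. Put
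\[v_c:=1+\frac1{d-\delta}>\frac1{\ve_0}.\]
Since $\rho^{d(v_c-1)}=1/b$, we have
\begin{equation}\label{eq:balance}
b^n(b^n\rho^L)^d=m^{dn}\rho^{d(L-v_cn)}.
\end{equation}

\begin{proposition}\label{p:coprime}
Let $L\ge v_cn/2$. Then $\sum_qN_m(q,L)^d\lessapprox m^{dn}$, where the sum is over all $q\sim b^n$ coprime to $b$ with $N_m(q,L)\ge m^ne^{-3c_0n}$.
\end{proposition}

\begin{proof}
Let $n$ be large and let $q$ occur in the sum. Lemma \ref{l:dilate}, with $\sigma=1/2$ and $\phi=c_0/100$, shows that Proposition \ref{p:inverse} applies to $q$. So for some $1\le k\le3n$,
\[q=q_0q_1,\qquad q_0=\gcd(q,b^k-1),\qquad q_1\le b^{\eta n}.\]
Let $q_0\sim b^{n_0}$ and $q_1\sim b^{n_1}$. Then $n\le n_0+n_1\le n+1$, $n_0\le n$ and $n_1\le\eta n+1$.

Let $X\subset K_L(m)$ be a set of $N_m(q,L)$ points in a coset of $\frac1q\Z$, and let $Z\subset\T$ be its image under $x\mapsto z=(b^k-1)x$. Then $Z$ lies in a coset of $\frac1{q_1}\Z$, and each fibre lies in a coset of $\frac1{q_0}\Z$. For $0\le j<L-3n$, the number
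\[z_j:=\{b^{j+k}x\}-\{b^jx\}\in(-\rho,\rho)\]
is the representative of $b^jz$ nearest to $0$. The point $m/(b-1)\in(\rho,2\rho)$ of $\T$ is fixed under multiplication by $b$. Hence $Z+m/(b-1)\subset K_{L-3n}(3m)$, and
\begin{equation}\label{eq:Z}
\#Z\le N_{3m}(q_1,L-3n)\le(3m)^{n_1}.
\end{equation}

Let $\omega=10^{-5}=100\eta$; we may assume that $\omega m\ge2$. Call an index $j\in[0,n_0)$ \emph{large} for $z$ if $|z_j|\ge\omega\rho$. Let $Z'$ be the set of $z\in Z$ with at most $n_0/4$ large indices.

We first show that most of $X$ lies over $Z'$. A point $x$ in the fibre of $z$ is determined by its first $n_0$ digits. If $j$ is large for $z$, then $\{b^jx\}$ is confined to a known interval of length at most $(1-\omega)\rho$, with an endpoint at $0$ or at $\rho$. The corresponding digit has at most $(1-\omega)m+1\le me^{-\omega/2}$ possible values. By \eqref{eq:Z}, the number of points of $X$ over $Z\setminus Z'$ is at most
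\[(3m)^{n_1}m^{n_0}e^{-\omega n_0/8}\ll m^ne^{-\omega n/10}.\]
As $3c_0<\omega/10$, this is less than $\#X/2$ for large $n$. Therefore $N_m(q,L)\le2m^{n_0}\#Z'$.

Next we show that
\begin{equation}\label{eq:Z'}
\#Z'\le n(3m)^{n_1}e^{-5n_1}.
\end{equation}
This is clear if $n_1=0$. Otherwise, $[0,n_0)$ contains at least $n_0/(2n_1)$ disjoint blocks of $n_1$ consecutive indices. For $z\in Z'$, one of them contains at most $n_1/2$ large indices. Since $\gcd(q_1,b)=1$, the digits $\lfloor b\{b^jz\}\rfloor$ with $j$ in this block determine $z$. Such a digit has at most $3m$ possible values, and at most $3\omega m$ if $j$ is not large. Choosing the block, its large indices and the digits, we get $\#Z'\le n2^{n_1}(3m)^{n_1}\omega^{n_1/2}$. This implies \eqref{eq:Z'}, because $2\sqrt\omega<e^{-5}$.

Altogether,
\[N_m(q,L)\le2n\,m^{n_0}\min\big\{N_{3m}(q_1,L-3n),\ (3m)^{n_1}e^{-5n_1}\big\}.\]
By the divisor bound, there are $\lessapprox1$ choices for $(k,q_0,n_1)$. Fix one, and apply Corollary \ref{c:tail} with $3m$ in place of $m$ and $c=5$. The sum over $q_1\sim b^{n_1}$ of the $d$-th power of the minimum is
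\[\ll b^{n_1}\big(b^{n_1}(3\rho)^{L-3n}\big)^d+(3m)^{dn_1}e^{-5(d-3/2)n_1}.\]
The first term is at most $m^{dn_1}$ by \eqref{eq:balance}, since $3\rho\le\sqrt\rho$ and $(L-3n)/2\ge v_cn/8\ge v_cn_1$. So is the second, since $5(d-3/2)\ge d\log3$. Finally, $m^{dn_0}m^{dn_1}\ll m^{dn}$.
\end{proof}

\subsection{Arbitrary denominators}
\begin{proof}[Completing the proof of Theorem \ref{t:count}]
We claim that
\begin{equation}\label{eq:critical}
\sum_{q\sim b^n}N_m(q,L)^d\lessapprox m^{dn}\qquad\text{for }L\ge v_cn.
\end{equation}
By Corollary \ref{c:tail} and \eqref{eq:balance}, the denominators with $N_m(q,L)\le m^ne^{-c_0n}$ contribute $O(m^{dn})$. Together with Proposition \ref{p:coprime}, this proves \eqref{eq:critical} for the sum restricted to $\gcd(q,b)=1$.

To remove this restriction, we use two inequalities for divisors $g$ of $b$:
\begin{equation}\label{eq:divisors}
\lceil\rho g\rceil\le g^\kappa,\qquad\text{and}\qquad\lceil\rho g\rceil\le\tfrac34g^\kappa\quad\text{if }2\le g\le\sqrt b.
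\end{equation}
They are clear if $g=b$ or $\rho g\le1$. If $1/\rho<g\le\sqrt b$, then $\lceil\rho g\rceil\le2\rho g\le2\sqrt\rho\,g^\kappa$. If $\sqrt b<g\le b/2$, then $g^\kappa-\rho g\ge(2^{1-\kappa}-1)\rho g\ge1$, because $1-\kappa\ge1/\log b$, $\rho g\ge b^{1/4}$ and $b$ is large.

Now let $n$ be large, $q\sim b^n$ and $N_m(q,L)>m^ne^{-c_0n}$. Put $q^{(j)}=q/\gcd(q,b^j)$ and $g_j=\gcd(q^{(j)},b)=q^{(j)}/q^{(j+1)}$. Multiplication by $b$ maps a coset of $\frac1{q^{(j)}}\Z$ onto a coset of $\frac1{q^{(j+1)}}\Z$, and each fibre has at most $\lceil\rho g_j\rceil$ points in $[0,\rho)$. Hence, for $q'=q^{(3n)}$,
\begin{equation}\label{eq:strip}
N_m(q,L)\le N_m(q',L-3n)\prod_{j<3n}\lceil\rho g_j\rceil\le(q/q')^\kappa N_m(q',L-3n).
\end{equation}
The sequence $(g_j)$ is non-increasing and has product at most $b^n$. If $\gcd(q',b)>1$, it follows that $2\le g_j\le\sqrt b$ for $2n\le j<3n$. Then \eqref{eq:trivial}, \eqref{eq:divisors} and the first inequality in \eqref{eq:strip} give $N_m(q,L)\ll(3/4)^nm^n$, a contradiction. So $q'$ is coprime to $b$.

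Let $q'\sim b^{n'}$. Then $(q/q')^\kappa\le m^{n-n'+1}$. There are $\lessapprox1$ choices for $n'$ and for the divisor $q/q'$ of $b^{3n}$, so it suffices to show that $\sum_{q'}N_m(q',L-3n)^d\lessapprox m^{dn'}$. Note that $L-3n\ge v_cn/2$. If $n'\le n/2$, we use the coprime case of \eqref{eq:critical}. If $n'>n/2$, then \eqref{eq:strip} gives
\[N_m(q',L-3n)\ge m^{n'-1}e^{-c_0n}\ge m^{n'}e^{-3c_0n'},\]
and we use Proposition \ref{p:coprime}. This proves \eqref{eq:critical}.

For $L<v_cn$, apply \eqref{eq:monotone} with $L'=\lceil v_cn\rceil$, and then \eqref{eq:critical} and \eqref{eq:balance}. We conclude that for all $L\ge0$,
\[\sum_{q\sim b^n}N_m(q,L)^d\lessapprox b^n(b^n\rho^L)^d+m^{dn}.\]
Given $0<r\le1$, choose $L$ with $b^{-L-1}<r\le b^{-L}$, so that $\rho^{dL}\asymp r^{d-\delta}$. The $r$-neighbourhood of $K$ lies in $[-1,2]$, and modulo $1$ it is covered by three translates of $K_L$. Hence $\cn(Q,r)\ll\sum_{q\le Q}N_m(q,L)^d$, and the theorem follows by summing over $n$.
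\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:line}: upper bounds}\label{s:upper}
Write $v=1+\tau$ and $r_n=b^{-(n-1)v}$, and take $\bta_q=\bta$ for all $q$. A point of $K^d\cap W_d(\tau,\bta)$ lies, for infinitely many $n$, within $r_n$ of one of the points counted by $\cn(b^n,r_n)$. Covering by the corresponding balls shows that
\begin{equation}\label{eq:cover}
\cn(b^n,r_n)\lessapprox b^{an}\quad\Longrightarrow\quad\hdim\big(K^d\cap W_d(\tau,\bta)\big)\le a/v.
\end{equation}
Under the hypotheses of Theorem \ref{t:main}, Theorem \ref{t:count} allows us to take
\[a=\max\{d+1-v(d-\delta),\ \delta\}=v\,s(\tau).\]
This is the upper bound in Theorem \ref{t:main}.

For Theorem \ref{t:line}, let $\beta=\ve/5$ and $\ve'=\min\{A^{-1/\beta},\beta^2/7\}$. Then $A\le\rho^{-\beta}$. Put $v^*=(1-3\beta)/(1-\kappa)$. If $v\le v^*$ and $L=\lfloor(n-1)v\rfloor$, then $(A/\rho)^L\le b^n$. So \eqref{eq:firstmoment} gives
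\[\cn(b^n,r_n)\ll\sum_{q\le b^n}N_m(q,L)\ll b^{(2-v(1-\kappa))n}.\]
For $v>v^*$, the count is at most the one for $v^*$. By \eqref{eq:cover}, for all $\tau>1$,
\begin{equation}\label{eq:upperline}
\hdim\big(K\cap W_1(\tau)\big)\le\max\Big\{\kappa+\frac2{1+\tau}-1,\ \frac{1+3\beta}{1+\tau}\Big\}.
\end{equation}
This contains both upper bounds in Theorem \ref{t:line}.

\section{Proof of Theorems \ref{t:main} and \ref{t:line}: lower bounds}\label{s:lower}
We keep the notation $v=1+\tau$, and put $\Omega(\tau)=\{\bx\in K^d:\tau(\bx)\ge\tau\}$. For each of the two branches we verify the hypotheses of Lemma \ref{l:cantor}.

\subsection{The second branch}
This bound comes from denominators that are powers of $b$, as in \cite{LSV,AW}. We include the short proof.

\begin{lemma}\label{l:second}
For all $d\ge1$ and $\tau>0$, we have $\ch^{\delta/v}(\Omega(\tau))=\infty$.
\end{lemma}

\begin{proof}
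Given $B$ and $\ve$, choose $v'$ with $\max\{1,v-\ve\}<v'<v$. Let $n$ be large and $L=\lceil v'n\rceil$. Let $\nu$ be uniform on the level $L$ cylinders in $B$ whose digits in positions $n+1,\dots,L$ all vanish. Condition (1) of Lemma \ref{l:cantor} holds with $q=b^n$. Up to level $n$ we have $\nu(B')=\mu(B')/\mu(B)$. From level $n$ to level $L$ we have $\nu(B')\le b^{-\delta n}/\mu(B)=o(b^{-L\delta/v})$.
\end{proof}

\subsection{The first branch}
Here we use prime denominators.

\begin{proposition}\label{p:first}
Let $d\ge1$ and $0<\beta\le1/10$. Suppose that $A\le\rho^{-\beta}$, $d(1-\kappa)\le\beta^2/7$ and
\[1+\frac1d<v\le\frac{1-3\beta}{1-\kappa}.\]
Then $\ch^s(\Omega(\tau))=\infty$ for $s=\delta+\frac{d+1}v-d$.
\end{proposition}

\begin{proof}
Note that $0<s<\delta$. Fix a cylinder $B$ and $\ve>0$, and choose $v'$ with $\max\{1+1/d,v-\ve\}<v'<v$. Let $n\to\infty$, and put $Q=b^n$ and $L=\lceil v'n\rceil$. In this proof, implied constants may also depend on $B$, $\beta$, $v$ and $v'$.

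Call a prime $q\in(Q/2,Q]$ \emph{good} if, for every $0\le k\le\beta n$, the functions of Lemma \ref{l:fourier} satisfy $\ce_{F^\pm}(q)\le\frac18m^{-k}\rho^L$. This condition does not depend on the interval $I$. The number of primes that are not good is
\[\ll nQ^\beta(A/\rho)^L\ll nQ^{\beta+(1+\beta)(1-3\beta)}\ll Q^{1-\beta},\]
so there are $\asymp Q/n$ good primes. Let $X_q=K_L\cap\frac1q\Z\subset[0,1)$. By \eqref{eq:poisson}, for every good $q$ and each of the $m^k$ intervals $I$ of $K_k$,
\begin{equation}\label{eq:local}
\tfrac18qm^{-k}\rho^L\le\#(X_q\cap I)\le5qm^{-k}\rho^L\qquad(k\le\beta n).
\end{equation}
Let $X$ be the union of the sets $(X_q^d\cap B)\setminus\{\bzero\}$ over the good primes $q$. This union is disjoint, and $Q\rho^L\to\infty$, so
\[M:=\#X\asymp n^{-1}Q^{d+1}\rho^{dL}\asymp n^{-1}Q^{d+1-v'(d-\delta)}.\]
Since $d+1-v'(d-\delta)>vs>v's$, we have
\begin{equation}\label{eq:atom}
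n^2/M=o(b^{-sL}).
\end{equation}

We shall delete $o(M)$ points from $X$, and give each cylinder the proportion of the remaining points that it contains. This defines $\nu$. Condition (1) of Lemma \ref{l:cantor} holds because $b^{-L}\le q^{-v'}$. By \eqref{eq:local}, cylinders $B'\subset B$ of level at most $\beta n$ satisfy
\begin{equation}\label{eq:coarse}
\nu(B')\le2\cdot40^d\,\mu(B')/\mu(B).
\end{equation}
It remains to show that
\begin{equation}\label{eq:fine}
\nu(B')=o(b^{-ks})\quad\text{uniformly for cylinders $B'$ of level }k\in(\beta n,L].
\end{equation}
Observe that a cylinder of level $k\ge2n$ contains at most one point of $X$, since distinct fractions with denominators at most $Q$ are at least $Q^{-2}$ apart.

\smallskip
\noindent{\bf Case 1}: $v>7/\beta$. No points are deleted. Here $s<2d\beta/7$, so $2s<\beta\delta$. For $k\le2n$, we apply \eqref{eq:coarse} to the cylinder of level $\lfloor\beta n\rfloor$ containing $B'$, and get $\nu(B')\ll Q^{-\beta\delta}=o(Q^{-2s})$. For $k\ge2n$, we use $\nu(B')\le1/M$ and \eqref{eq:atom}.

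\smallskip
\noindent{\bf Case 2}: $v\le7/\beta$. Now
\begin{equation}\label{eq:smallv}
dv(1-\kappa)\le\beta,\qquad\text{and hence}\qquad(A/\rho)^{dL}\ll Q^{1/5}.
\end{equation}
Let $k_1=\lceil(1+1/d)n\rceil\le L$. Let $T$ be the number of ordered pairs of points of $X$ lying in a common cylinder of level $k_1$. We claim that
\begin{equation}\label{eq:pairs}
T\ll nM.
\end{equation}
For $d=1$ we have $T=M$. Let $d\ge2$ and $H=Q^{1/d}$. If $\bx\in X_q^d$ and $\bx'\in X_{q'}^d$ form such a pair, then $\|q'\bx\|\le1/H$, and $\bx'$ is determined by $\bx$ and $q'$. Let $F=F^+$ be the majorant of $\one_{K_L}$ from Lemma \ref{l:fourier}. Let $\Phi\ge0$ be a multiple of a Fej\'er kernel, of degree at most $H$, with $|\widehat\Phi|\ll1/H$ and $\Phi(y)\ge1$ for $\|y\|\le1/H$. Then
\[T\le\sum_q\sum_{q'\le Q}\bigg(\sum_{p\bmod q}F\Big(\frac pq\Big)\Phi\Big(\frac{q'p}q\Big)\bigg)^d\ll Q^{d-1}\sum_{\bxi\in\Z^d}R(\bxi)\prod_{i=1}^d|\widehat F(\xi_i)|,\]
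where $q$ runs over the primes in $(Q/2,Q]$, and $R(\bxi)$ counts the triples $(q,q',\ba)$ with $\ba\in\Z^d$, $|\ba|\le H$ and $\bxi+q'\ba\equiv\bzero\pmod q$.

If $\ba\ne\bzero$, then $q$ and $\ba$ leave at most two choices for $q'$. Hence $R(\bzero)\ll Q^2$. Now let $\bxi\ne\bzero$. If $\ba=\bzero$, then $q$ divides $\bxi$, and there are $O(Q\log(2|\bxi|))$ such triples. There are $O(H)$ non-zero $\ba$ parallel to $\bxi$, and they give $O(QH)$ triples. For every other $\ba$, the prime $q$ divides a non-zero integer $\xi_ia_j-\xi_ja_i$, which gives $O(H^d\log(2H|\bxi|))$ triples. So $R(\bxi)\ll Q^{3/2}\log(2|\bxi|)$. By Lemma \ref{l:fourier} and \eqref{eq:smallv},
\[T\ll Q^{d-1}\big(Q^2\rho^{dL}+Q^{3/2}A^{dL}\big)\ll Q^{d+1}\rho^{dL},\]
which proves \eqref{eq:pairs}.

Delete the points of every level $k_1$ cylinder containing more than $n^2$ points of $X$. By \eqref{eq:pairs}, only $O(M/n)$ points are lost. For $k\ge k_1$, \eqref{eq:fine} now follows from \eqref{eq:atom}. For $\beta n<k<k_1$,
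\[\nu(B')\ll\frac{n^2m^{d(k_1-k)}}M\ll n^3b^{-k\delta}Q^{(1-\kappa)(dv'-d-1)}.\]
Since $\delta-s=(dv-d-1)/v$, and $1-\kappa\le\beta/v$ by \eqref{eq:smallv}, we have
\[b^{-k(\delta-s)}\le Q^{-(1-\kappa)(dv-d-1)}.\]
Thus $\nu(B')\ll n^3Q^{-(1-\kappa)d(v-v')}b^{-ks}$, and \eqref{eq:fine} follows.
\end{proof}

\begin{proof}[Completing the proof of Theorem \ref{t:main}]
We may assume that $\ve_0\le\min\{A^{-10},1/700\}$. If $v\le v_c$, then $v(1-\kappa)\le1-\kappa+1/d\le7/10$, so Proposition \ref{p:first} applies with $\beta=1/10$. If $v\ge v_c$, we use Lemma \ref{l:second}. In both cases $\ch^{s(\tau)}(\Omega(\tau))=\infty$.

The function $s(\tau)$ is strictly decreasing. By Section \ref{s:upper}, each of the sets $K^d\cap W_d(\tau+1/i)$, $i\in\N$, is therefore $\ch^{s(\tau)}$-null. Removing them from $\Omega(\tau)$ leaves $K^d\cap E_d(\tau)$, which consequently has infinite $\ch^{s(\tau)}$-measure. Finally, $W_d(\tau)\supset E_d(\tau')$ for every $\tau'>\tau$. Letting $\tau'\downarrow\tau$ gives $\hdim(K^d\cap W_d(\tau))\ge s(\tau)$.
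\end{proof}

\begin{proof}[Completing the proof of Theorem \ref{t:line}]
With $\beta$ and $\ve'$ as in Section \ref{s:upper}, Proposition \ref{p:first} applies for $d=1$ and $2<v\le v^*$. In this range the maximum in \eqref{eq:upperline} is its first term. Since $v^*>(1-\ve)/(1-\kappa)$, the argument just given proves (1). The lower bound in (2) follows from Lemma \ref{l:second}, applied with $\tau'\downarrow\tau$.
\end{proof}

\end{document}
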